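\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sym}{\mathbb{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lmax}{\lambda_{\max}}

\begin{document}

\title[Equations with gradient-dependent principal part]
{Uniqueness and non-uniqueness for uniformly elliptic equations with gradient-dependent principal part}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, on the H\"older scale, how regular $f$ has to be for the Dirichlet problem for $F(D^2u,Du)=f(x)$ to have only one viscosity solution. Here $F$ is uniformly elliptic, its principal part is Lipschitz in the gradient, and no convexity is assumed. Uniqueness holds in every dimension if $f$ is Lipschitz or, more generally, has modulus of continuity $Cs|\log s|^2$. In each dimension $n\ge61$ it fails for some $F$ and some $f$ with modulus $Cs|\log s|^{400}$. This $f$ is H\"older continuous of every order below one.
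\end{abstract}

\maketitle

\noindent\textbf{AMS 2020:} 35J60, 35D40, 35A02, 35B51

\section{Introduction}
We consider Dirichlet problems
\begin{align}\label{E:DP}
F(D^2u,Du)=f(x)\quad\text{in }\Omega,\qquad u=g\quad\text{on }\partial\Omega,
\end{align}
in which $F$ is uniformly elliptic and the principal part may depend on the gradient, i.e.,
\begin{align}\label{E:Lip}
|F(M,p)-F(M,q)|\le L\,|p-q|\,(1+|M|).
\end{align}
The factor $|M|$ is already present for quasilinear operators $\tr(a(p)M)$ with Lipschitz $a$. Non-convex examples are the Isaacs-type operators
\begin{align*}
F(M,p)=\sup_\alpha\inf_\beta\big[\tr(a^{\alpha\beta}(p)M)+H^{\alpha\beta}(p)\big]
\end{align*}
with equi-Lipschitz coefficients. The variable $x$ enters \eqref{E:DP} only through $f$, and there is no zeroth-order term. We ask whether viscosity solutions are unique.

Formally they are. The difference $w$ of two solutions $u$ and $v$ solves a uniformly elliptic linear equation
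\begin{align}\label{E:linear}
\tr(aD^2w)+b\cdot Dw=0,\qquad |b|\le L(1+|D^2u|).
\end{align}
Aleksandrov's maximum principle \cite[Theorem~9.1]{GT} therefore gives uniqueness in $W^{2,n}$, whatever $f$ is. Viscosity solutions are unique for every continuous $f$ if a term $-\eps u$ is added to $F$, or if the factor $|M|$ is removed from \eqref{E:Lip} (see \cite[sections~3 and~5.C]{CIL}). Barles and Busca \cite{BB} allow gradient-dependent principal parts without a zeroth-order term, for equations that do not depend on $x$. To our knowledge, the case of \eqref{E:Lip} with a non-constant $f$ has remained undecided.

We show that the answer depends on the modulus of continuity of $f$.
\begin{itemize}
\item If $f$ has a concave modulus $\omega$ with $\int_0^1(s\,\omega(s))^{-1/2}\,ds=\infty$, then \eqref{E:DP} has exactly one solution (Theorems~\ref{T:Comparison} and~\ref{T:Unique}). This covers Lipschitz $f$ and the modulus $Cs|\log s|^2$.
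\item For $n\ge61$, there are $F$, $g$, and an $f$ with modulus $Cs|\log s|^{400}$ for which \eqref{E:DP} has two solutions in a ball (Theorem~\ref{T:Nonunique}).
\end{itemize}
The second statement is our main result. Together, the two show that in these dimensions $f\in C^{0,\gamma}$ guarantees uniqueness if and only if $\gamma=1$.

\subsection{Related literature}
Comparison principles that use uniform ellipticity in place of strict monotonicity in $u$ go back to Jensen \cite{Jensen}, Trudinger \cite{Tr1}, and Ishii and Lions \cite{IL}. Later results, such as \cite{JS,Krylov}, allow rough dependence on $x$, but their second-order coefficients do not depend on $Du$.

The non-uniqueness examples known to us have other causes. The linear equations of Nadirashvili \cite{Nad} and Safonov \cite{Saf} have discontinuous coefficients. The infinity Laplace equation in \cite{PSSW} is degenerate. In our example, $F$ is uniformly elliptic, locally Lipschitz, and independent of $x$.

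In view of \eqref{E:linear}, a counterexample needs solutions with very large Hessians. Solutions of $F(D^2u)=0$ with unbounded Hessian were found by Nadirashvili and Vl\u{a}du\c{t} \cite{NV}. Recently, Chu \cite{Chu} obtained solutions with large singular sets, and Le, Sun, and Tran \cite{LST} disproved interior $W^{1,1}$ estimates for linear equations. We do not use these examples. We do follow \cite{NV} in constructing the function first and the operator afterwards.

\subsection{The difficulties and how they are handled}
Making a subsolution strict changes its gradient, and by \eqref{E:Lip} the resulting error is proportional to the Hessian. As in \cite{IL}, ellipticity makes this error quadratic: with penalization parameter $\eps$, a change of size $\delta$ costs $\delta^2/\eps$. The right-hand side costs $\omega(\eps)$. To balance the two, we let $\eps$ depend on the point and use the same function as a Hopf barrier.

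In the counterexample, the difference of a subsolution $u$ and a supersolution $v$ has a strict, infinitely flat maximum. There are three obstacles.

First, the Hessian of $u$ must be large on a substantial set, while differences of its values stay uniformly indefinite. We superpose corrugations on finer and finer scales, in the spirit of Nash \cite{Nash}. Each of them oscillates quickly in two thirds of the variables, and indefiniteness is read off from the remaining third.

Second, the drift in \eqref{E:linear} is then large only on certain small cubes. A corrector moves the concavity of $u-v$ into these cubes.

Third, an operator that does not see $x$ has to reconcile the jets of $u$ and $v$ at different points. We gain the necessary room by adding to both functions a term whose Hessian is a snowflake embedding of the kind introduced by Assouad \cite{Assouad}. This term produces $f$.

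\subsection{Organization of the paper}
Section~\ref{S:Setting} fixes notation, and section~\ref{S:Viscosity} states the standing assumption and the notion of solution. Section~\ref{S:Comparison} proves a strong comparison principle. Section~\ref{S:Existence} constructs the largest and smallest solutions and deduces uniqueness. The main construction occupies section~\ref{S:Cascade}, and section~\ref{S:Nonunique} turns it into the counterexample. The snowflake embedding is built in the appendix.

\section{Setting and notation}\label{S:Setting}
Let $\Omega\subset\R^n$ be a bounded domain with $C^2$ boundary. The open ball of radius $R$ about the origin is $B_R$. The space $\Sym^n$ of symmetric matrices carries the operator norm $|\cdot|$, and $\lmax(M)$ is the largest eigenvalue of $M$. A matrix is \emph{indefinite} if it has a positive and a negative eigenvalue. Note that
\begin{align}\label{E:traceless}
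\lmax(M)\ge |M|/n\qquad\text{if }\tr M=0.
\end{align}
For $0<\lambda\le\Lambda$, the Pucci operators are
\begin{align*}
\cM^+(M):=\sup_{\lambda I\le A\le\Lambda I}\tr(AM),\qquad \cM^-(M):=-\cM^+(-M).
\end{align*}
A function $\varphi$ \emph{touches} $u$ from above at $x$ if $\varphi\ge u$ near $x$ and $\varphi(x)=u(x)$. Touching from below is defined in the same way.

\section{Viscosity solutions}\label{S:Viscosity}
Fix $F:\Sym^n\times\R^n\to\R$, $f\in C(\overline\Omega)$, and $g\in C(\partial\Omega)$. We work under the following hypothesis.

\begin{assumption}\label{A:F}
There are constants $0<\lambda\le\Lambda$ and $L\ge0$ with these properties.

(i) For all $M,M'\in\Sym^n$ and $p\in\R^n$,
\begin{align*}
\cM^-(M-M')\le F(M,p)-F(M',p)\le\cM^+(M-M').
\end{align*}

(ii) Inequality \eqref{E:Lip} holds for all $M\in\Sym^n$ and $p,q\in\R^n$.
\end{assumption}

\begin{definition}
(i) An upper semicontinuous $u:\Omega\to\R$ is a \emph{subsolution} if $F(D^2\varphi(x),D\varphi(x))\ge f(x)$ whenever $\varphi\in C^2$ touches $u$ from above at $x$.

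(ii) A lower semicontinuous $v:\Omega\to\R$ is a \emph{supersolution} if the reverse inequality holds whenever $\varphi\in C^2$ touches $v$ from below at $x$.

(iii) A \emph{subsolution of \eqref{E:DP}} is a subsolution that is upper semicontinuous on $\overline\Omega$ and at most $g$ on $\partial\Omega$. Supersolutions of \eqref{E:DP} are defined symmetrically. A \emph{solution} is both a sub- and a supersolution.
\end{definition}

\begin{remark}\label{R:C1}
Under Assumption~\ref{A:F}, every solution belongs to $C^1(\Omega)$. Indeed, solutions are locally Lipschitz (\cite{IL,Tr3}), and Lipschitz solutions have locally H\"older continuous gradients (\cite{Tr2}). We use this known result only for Theorem~\ref{T:Unique}.
\end{remark}

\section{Comparison principle}\label{S:Comparison}
The next condition on $f$ is imposed only where we say so.

\begin{assumption}\label{A:f}
We have $|f(x)-f(y)|\le\omega(|x-y|)$, where $\omega$ is continuous, concave, and non-decreasing on $[0,\infty)$, vanishes exactly at $0$, and satisfies
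\begin{align}\label{E:Osgood}
\int_0^1\frac{ds}{\sqrt{s\,\omega(s)}}=\infty.
\end{align}
\end{assumption}

\begin{theorem}\label{T:Comparison}
Let Assumption~\ref{A:f} hold. Let $u$ be a subsolution and $v$ a supersolution, one of which is in $C^1(\Omega)$. If $u-v$ attains its maximum over $\Omega$, then $u-v$ is constant.
\end{theorem}

\begin{proof}
By symmetry, let $v\in C^1(\Omega)$. We may assume that the maximum is $0$. Replacing $\omega(s)$ by $\int_1^2\omega(ts)\,dt$, which lies between $\omega(s)$ and $2\omega(s)$, we may also assume that $\omega\in C^1(0,\infty)$.

Suppose that the relatively closed set $Z:=\{u=v\}$ is not $\Omega$. Then some closed ball in $\Omega$, with center $x_*$, meets $Z$ only in one boundary point $x_0$. The function $z(x):=|x_0-x_*|^2-|x-x_*|^2$ vanishes at $x_0$ and is negative on $Z\setminus\{x_0\}$. Fix $\theta\in(0,1)$ with
\begin{align}\label{E:theta}
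(1+4n\Lambda+2L+4L^2/\lambda)\,\theta<\lambda/4.
\end{align}
Put $p_0:=Dv(x_0)$. Choose a closed ball $B\subset\Omega$ about $x_0$ on which $|Dv-p_0|\le\theta/2$ and $Dz\ne0$. Choose $\eta>0$ with $z\le-2\eta$ on $Z\cap\partial B$.

(i) The penalization parameter: For $A\ge1$ and $\delta>0$, let $e$ solve
\begin{align*}
e'=A\sqrt{e\,\omega(e)},\qquad e(0)=\delta.
\end{align*}
By \eqref{E:Osgood} and concavity, $e$ is positive and $C^2$ on $\R$, and $e,e'\to0$ locally uniformly as $\delta\downarrow0$. Moreover $e''\ge A^2\omega(e)/2$, and $e'/e\ge A\sqrt{\omega(1)}$ where $e\le1$. Put
\begin{align*}
\eps:=e\circ z,\qquad G:=|D\eps|^2/\eps=A^2\omega(\eps)|Dz|^2.
\end{align*}
Then $\cM^-(D^2\eps)\ge\lambda G/2-2n\Lambda e'(z)$ and $e'(z)/G=e(z)/(e'(z)|Dz|^2)$. Hence we can fix $A$ so large that, for all small $\delta$,
\begin{align}\label{E:eps}
\cM^-(D^2\eps)\ge\frac\lambda4G\ \text{ and }\ |D\eps|+\omega(\eps)\le\theta^2G\ \text{ on }B,\qquad e(-\eta)\le\frac\delta2.
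\end{align}

(ii) Doubling: Let $(\bar x,\bar y)$ maximize $u(x)-v(y)-\varphi(x,y)$ over $B\times B$, where\footnote{Subtracting a linear function when one of the two functions is $C^1$ is a device from \cite[section~5.A]{CIL}.}
\begin{align*}
\varphi(x,y):=p_0\cdot(x-y)+\frac{|x-y|^2}{2\eps(x)}-\theta\eps(x).
\end{align*}
We have $|v(x)-v(y)-p_0\cdot(x-y)|\le\theta|x-y|/2$ on $B\times B$. Comparing with $(\bar x,\bar x)$ shows that $q:=(\bar x-\bar y)/\eps(\bar x)$ satisfies $|q|\le\theta$. Comparing with $(x_0,x_0)$ gives
\begin{align*}
\theta\delta\le(u-v)(\bar x)+(\theta+\theta^2/8)\,\eps(\bar x).
\end{align*}
Thus $\eps(\bar x)>\delta/2$, so that $z(\bar x)>-\eta$, and all limit points of $\bar x$ as $\delta\downarrow0$ lie in $Z$. We can therefore fix $\delta$ so small that $\bar x$ and $\bar y$ are interior to $B$ and $2L|D\eps|\le\lambda/2$ on $B$.

(iii) The contradiction: With $\vartheta:=\theta+|q|^2/2\in[\theta,2\theta]$ and $p:=p_0+q$, we can write
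\begin{align*}
\varphi(x,y)=p\cdot(x-y)-\vartheta\eps(x)+\frac{|x-y-\eps(x)q|^2}{2\eps(x)}.
\end{align*}
The vector inside the square vanishes at $(\bar x,\bar y)$. From now on, $\eps$, its derivatives, and $G$ are evaluated at $\bar x$. By \cite[Theorem~3.2]{CIL}, there are $M_1,M_2\in\Sym^n$ with
\begin{align*}
F(M_1,p-\vartheta D\eps)\ge f(\bar x),\qquad F(M_2,p)\le f(\bar y),
\end{align*}
and, for all $\xi,\zeta\in\R^n$,
\begin{align*}
M_1\xi\cdot\xi-M_2\zeta\cdot\zeta\le-\vartheta D^2\eps\,\xi\cdot\xi+\frac1\eps|\xi-\zeta-(D\eps\cdot\xi)q|^2+\theta^2G(|\xi|^2+|\zeta|^2).
\end{align*}
The matrices $M_1':=M_1+\vartheta D^2\eps-3\theta^2GI$ and $M_2':=M_2+\theta^2GI$ then satisfy $M_1'\xi\cdot\xi-M_2'\zeta\cdot\zeta\le2|\xi-\zeta|^2/\eps$. With $\zeta=\xi+\nu$, this reads
\begin{align*}
(M_2'-M_1')\xi\cdot\xi+2M_2'\xi\cdot\nu+(M_2'+2I/\eps)\nu\cdot\nu\ge0.
\end{align*}
So $M_1'\le M_2'$. With $d:=|M_2'-M_1'|$, the Cauchy--Schwarz inequality gives $|M_2'|^2\le d(|M_2'|+2/\eps)$, and hence $|M_2'|\le d+\sqrt{2d/\eps}$. By Assumption~\ref{A:F} and \eqref{E:eps},
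\begin{align*}
f(\bar x)&\le F(M_2',p-\vartheta D\eps)-\lambda d-\tfrac\lambda4\theta G+3n\Lambda\theta^2G\\
&\le f(\bar y)+2L\theta|D\eps|\big(1+d+\sqrt{2d/\eps}\big)-\lambda d-\tfrac\lambda4\theta G+4n\Lambda\theta^2G.
\end{align*}
The three terms containing $L$ are at most $2L\theta^2G$, $\lambda d/2$, and $\lambda d/2+4L^2\theta^2G/\lambda$, respectively. Also $f(\bar y)-f(\bar x)\le\omega(\eps)\le\theta^2G$. Since $G>0$, this contradicts \eqref{E:theta}.
\end{proof}

\section{Existence}\label{S:Existence}
Extremal solutions exist for every continuous $f$. When the factor $|M|$ is absent from \eqref{E:Lip}, this is proved in \cite{CKLS}.

\begin{proposition}\label{P:Extremal}
Problem \eqref{E:DP} has solutions $\underline u$ and $\overline u$ such that $u\le\overline u$ for each subsolution $u$ of \eqref{E:DP} and $v\ge\underline u$ for each supersolution $v$ of \eqref{E:DP}.
\end{proposition}

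\begin{theorem}\label{T:Unique}
Under Assumption~\ref{A:f}, problem \eqref{E:DP} has exactly one solution, and each of its subsolutions lies below each of its supersolutions.
\end{theorem}

\subsection{Proof of Proposition~\ref{P:Extremal}}
Let $C_0:=1+\max|f-F(0,0)|$. By \cite{CKLS}, there are viscosity solutions $b^\pm\in C(\overline\Omega)$ of
\begin{align*}
\cM^\pm(D^2b^\pm)\pm L|Db^\pm|=\mp C_0\ \text{ in }\Omega,\qquad b^\pm=g\ \text{ on }\partial\Omega.
\end{align*}
Assumption~\ref{A:F} implies
\begin{align}\label{E:extremal}
\cM^-(M)-L|p|\le F(M,p)-F(0,0)\le\cM^+(M)+L|p|.
\end{align}
Thus $b^+$ satisfies $F\le f-1$ and $b^-$ satisfies $F\ge f+1$ in the viscosity sense. Each subsolution of \eqref{E:DP}, in particular $b^-$, is a strict subsolution of the equation for $b^+$ and so lies below $b^+$ (\cite[section~5.C]{CIL}).

Let $C_1\ge1$ bound $|b^\pm|$, let $0<\eps\le1/(2C_1)$, and consider
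\begin{align}\label{E:discounted}
F(D^2u,Du)-\eps(u-C_1)=f(x).
\end{align}
This equation obeys the comparison principle (\cite[Theorem~3.3 and Example~3.6]{CIL}). Since $b^-$ is a subsolution and $b^+$ a supersolution, Perron's method (\cite[Theorem~4.1]{CIL}) gives a solution $u_\eps$ with $b^-\le u_\eps\le b^+$. A subsolution $u$ of \eqref{E:DP} is at most $C_1$. It is therefore a subsolution of \eqref{E:discounted}, and $u\le u_\eps$.

By \eqref{E:extremal}, the Krylov--Safonov estimate (see \cite{Tr1}), and the bounds $b^\pm$, a sequence of the $u_\eps$ converges uniformly on $\overline\Omega$ as $\eps\downarrow0$. Its limit is the required solution $\overline u$. The construction of $\underline u$ is symmetric. \qed

\subsection{Proof of Theorem~\ref{T:Unique}}
By Remark~\ref{R:C1}, Theorem~\ref{T:Comparison} applies to $\overline u$ and $\underline u$. Their difference vanishes on $\partial\Omega$, so it cannot have a positive maximum. Hence $u\le\overline u\le\underline u\le v$ for all subsolutions $u$ and supersolutions $v$ of \eqref{E:DP}. \qed

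\section{Functions with indefinite Hessian increments}\label{S:Cascade}
In this section, $N:=39$, $x\in\R^N$, and $Q:=[-1,1]^N$. We construct a function $u_0$ with large Hessian and a corrector $\psi$ that has a direction of convexity except where this Hessian is large.

\begin{proposition}\label{P:u0}
There are constants $R_0,c,C>0$, a closed nowhere dense set $\Sigma_0\ni0$, and continuous functions $u_0:\R^N\to\R$ and $\psi:B_{R_0}\to\R$ with the following properties.

(i) We have $|u_0(x)|\le C|x|^{12}$, and $u_0$ is smooth off $\Sigma_0$. No $C^2$ function touches $u_0$ from either side at a point of $\Sigma_0\setminus\{0\}$.

(ii) If $x,\tilde x\notin\Sigma_0$ and $\Delta:=D^2u_0(\tilde x)-D^2u_0(x)$, then
\begin{align*}
\lmax(\Delta)\ge c|\Delta|-C|x-\tilde x|.
\end{align*}

(iii) We have $c|x|^8\le\psi(x)\le C|x|^8$. For each $x\in B_{R_0}\setminus\{0\}$, there are a number $b\in[1,C|x|^{-8}]$ and a smooth function $\psi_x$ touching $\psi$ from below at $x$ such that $|D\psi_x(x)|\le C|x|^4$, $|D^2\psi_x(x)|\le Cb$, and one of the following holds:
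\begin{itemize}
\item[(a)] $D^2\psi_x(x)\ge\frac b2I$;
\item[(b)] $x$ is regular and $\lmax(D^2\psi_x(x))\ge\frac b2$;
\item[(c)] $x$ is regular and $|D^2u_0(x)|\ge cb|x|^{-4}$.
\end{itemize}
Here $x$ is called \emph{regular} if, on the ball of radius $c|x|^{64}$ about $x$, the function $u_0$ is smooth and $|D^2u_0|+|D^3u_0|\le C|x|^{-64}$.
\end{proposition}

\subsection{A basic profile}
Split the coordinates into three blocks of $13$, numbered by the integers modulo $3$. For $M\in\Sym^N$, let $M^{[k]}\in\Sym^{13}$ be the $k$-th diagonal block. Denote the coordinates of block $k$ by $(\xi,\eta)\in\R^9\times\R^4$ and put
\begin{align*}
q_k(x):=\tfrac12(\eta_1^2+\eta_2^2-\eta_3^2-\eta_4^2),\qquad J:=(D^2q_k)^{[k]}.
\end{align*}

\begin{lemma}\label{L:Profile}
There are $a\in(0,\frac1{6N}]$, $c_0>0$, cubic forms $P_k$, and smooth functions $\Psi_k$ supported in the interior of $Q$, depending only on $k$ modulo $3$, such that the following holds.

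(i) The linear map $\ell_k(x):=(D^2P_k(x))^{[k]}$ has traceless values and satisfies $\lmax(\ell_k(x))\ge c_0|x|$. The other two diagonal blocks of $D^2P_k$ vanish, and so does $D^2_\eta P_k$.

(ii) $\Psi_k=q_k+P_k$ in a neighborhood of $aQ$.

(iii) $\lmax\big(\pm((D^2\Psi_k(x))^{[k]}-J)\big)\ge c_0$ for both signs and all $x\notin aQ$.
\end{lemma}

\begin{proof}
Let $p(\xi):=\xi_1\xi_2\xi_3+\xi_4\xi_5\xi_6+\xi_7\xi_8\xi_9$. The map $\xi\mapsto D^2p(\xi)$ is a linear injection into the $44$-dimensional space of traceless matrices in $\Sym^9$. For each of the $30$ coordinates $x_l$ that are not among the $\xi$'s, choose a traceless $Y_l\in\Sym^9$, in such a way that the $Y_l$ are linearly independent modulo the range of this map. For $\delta>0$, put
\begin{align*}
P_k(x):=\delta\Big(p(\xi)+\tfrac12\sum\nolimits_l x_l\,Y_l\xi\cdot\xi\Big).
\end{align*}
Then $x\mapsto D^2_\xi P_k(x)$ is injective, and (i) follows from \eqref{E:traceless}.

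Let $\chi\in C_c^\infty(B_1)$ equal $1$ near $\overline{B}_{1/2}$. Let $\gamma_1$ be smooth and concave on $[0,\infty)$, with $\gamma_1(0)=0$ and $\gamma_1=1$ on $[1/4,\infty)$. Let $\gamma_2$ be smooth, equal to $0$ near $0$ and to $1$ on $[1,\infty)$. For $t_0\in(0,1/2)$, put
\begin{align*}
\gamma(t):=\gamma_1(t^{3/2})\,\gamma_2(t/t_0),\qquad \Psi_k:=(1-\gamma(|x|))\,q_k+\chi P_k.
\end{align*}
Then (ii) holds for small $a$. We show that block $k$ of the Hessian of $\Psi_k-q_k=\chi P_k-\gamma q_k$ is indefinite at each $x\ne0$. Since it equals $-J$ outside $Q$, part (iii) then follows by compactness.

For $|x|\ge1/2$, the block is $-J+O(\delta)$, and we fix $\delta$ small. For $0<|x|\le t_0$, it is $\ell_k(x)+O(|x|^{3/2})$ uniformly in $t_0$, and we fix $t_0$ small. For $t=|x|\in[t_0,1/2]$, concavity gives $\gamma>0$ and $0\le t\gamma'\le\frac32\gamma$. Take a unit vector $e\perp x$ in the $(\eta_1,\eta_2)$-plane. Then $\partial_e^2P_k=0$ and, since $|q_k|\le t^2/2$,
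\begin{align*}
\partial_e^2(\gamma q_k)=\gamma+q_k\gamma'/t\ge\gamma/4.
\end{align*}
A unit vector $e\perp x$ in the $(\eta_3,\eta_4)$-plane gives $\partial_e^2(\gamma q_k)\le-\gamma/4$ in the same way.
\end{proof}

\subsection{A sum of rescaled profiles}
We use a parameter $\sigma\in(0,a/16]$ and an integer $K$. First $\sigma$ will be fixed small, and then $K$ large. Put
\begin{align*}
r:=\sigma^3K^{-2},\qquad\Theta:=\sigma^6K,
\end{align*}
and assume throughout that $\Theta\ge2/\sigma$. Let $D_k$ be the diagonal matrix with entries $1$ on block $k$ and $1/K$ elsewhere. For $k\in\Z$, define
\begin{align*}
S_0:=I,\qquad S_{k+1}:=\sigma D_kS_k,\qquad A_k:=(\sigma^4/K)^k,\qquad h_k:=A_k\big(S_k^{[k]}\big)^{-2},
\end{align*}
where the blocks $S_j^{[k]}$ are read as scalars. Then $S_{k+3}=rS_k$, $h_0=1$, and $h_{k+3}=\Theta h_k$. For $k-j=1,2,3$, the ratio $A_j(S_j^{[k]})^{-2}/h_k$ equals $(\sigma^2K)^{-1}$, $(\sigma^2K)^{-2}$, and $\Theta^{-1}$, respectively. Lowering $j$ by $3$ divides it by $\Theta$. Hence
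\begin{align}\label{E:past}
\sum_{j<k}A_j\big(S_j^{[k]}\big)^{-2}\le\frac{3h_k}{\Theta-1}\le3\sigma h_k.
\end{align}

Next we define finite sets $\mathcal V_k$ of \emph{centers} of generation $k$. A center is always understood together with its generation. The \emph{box} of $v\in\mathcal V_k$ is $v+S_kQ$, and its \emph{core} is $v+aS_kQ$.

Let $\mathcal V_k:=\{0\}$ for $k\le0$, each of these centers being the parent of the next. Suppose that $v\in\mathcal V_k$ has been constructed and lies in the boxes of its ancestors $v_j\in\mathcal V_j$, $j\le k$, where $v_k=v$. The series
\begin{align*}
T_v(x):=\sum_{j\le k}A_j\,(q_j+P_j)\big(S_j^{-1}(x-v_j)\big)
\end{align*}
converges geometrically to a cubic polynomial. It is harmonic because each diagonal block of the Hessian of each term is traceless. Only the terms with $j\equiv k$ modulo $3$ contribute to block $k$. With $\alpha:=\sum_{t\ge0}(r/\Theta)^t$ and $\beta:=\sum_{t\ge0}\Theta^{-t}$, both in $[1,1+\sigma]$, we obtain
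\begin{align}\label{E:block}
(D^2T_v(x))^{[k]}=h_k\big[\beta J+\alpha\,\ell_k(\zeta_v(x))\big],
\end{align}
where
\begin{align*}
\zeta_v(x):=S_k^{-1}(x-v)+\frac1\alpha\sum_{t\ge1}\Theta^{-t}S_{k-3t}^{-1}(v-v_{k-3t}).
\end{align*}
The second term lies in $\sigma Q$.

Let $\mathcal N_k$ be the set of $\nu\in\{0,\dots,K-1\}^N$ that vanish on block $k$. If $k\ge0$, the \emph{children} of $v$ are the points $v'$ with
\begin{align*}
\zeta_v(v')=3\sigma D_k\nu,\qquad\nu\in\mathcal N_k,
\end{align*}
and $\mathcal V_{k+1}$ consists of all children of centers in $\mathcal V_k$.\footnote{Using $\zeta_v$ in place of $S_k^{-1}(x-v)$ ensures that the children sit at the same values of the block \eqref{E:block} for every $v\in\mathcal V_k$.} The map $\zeta_v$ sends the boxes of the children to the disjoint subsets $\sigma D_k(3\nu+Q)$ of $3\sigma Q$. Thus
\begin{align}\label{E:nested}
v'+S_{k+1}Q\subset v+4\sigma S_kQ\subset v+\tfrac a4S_kQ.
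\end{align}
So the recursion continues, and boxes of one generation are disjoint.

Put
\begin{align*}
U_k(x):=A_k\sum_{v\in\mathcal V_k}\Psi_k\big(S_k^{-1}(x-v)\big),\qquad U:=\sum_{k\ge1}U_k.
\end{align*}
The function $U$ is continuous and supported in $\frac a4Q$. It is smooth off the compact nowhere dense set $\Sigma$ of points that lie in boxes of all generations. Let $T$ be the polynomial of the center of generation $0$. On the core of $v\in\mathcal V_k$, $k\ge0$, we have
\begin{align}\label{E:core}
U=T_v-T+\sum_{j>k}U_j.
\end{align}
For $x\in aQ\setminus\Sigma$, put $H(x):=D^2(U+T)(x)=\sum_{j\in\Z}D^2U_j(x)$.

\begin{lemma}\label{L:Cascade}
For a suitable $\sigma$ and all large $K$, the following holds.

(i) There is $\kappa>0$ such that $\lmax(M-M')\ge\kappa|M-M'|$ for all $M,M'$ in
\begin{align*}
\mathcal K:=\{0\}\cup\{\Theta^tH(x):t\in\Z,\ x\in aQ\setminus\Sigma\}.
\end{align*}

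(ii) No $C^2$ function touches $U$ from either side at a point of $\Sigma$.
\end{lemma}

\begin{proof}
We write $C_*$ for constants that depend only on the functions in Lemma~\ref{L:Profile}, and $C_K$ for constants that may also depend on $\sigma$ and $K$.

(i) For $\zeta\in\R^N$, define
\begin{align*}
G_k(\zeta):=\frac{A_{k+1}}{h_k}\sum_{\nu\in\mathcal N_k}S_{k+1}^{-1}\,D^2\Psi_{k+1}\big((\sigma D_k)^{-1}\zeta-3\nu\big)\,S_{k+1}^{-1}.
\end{align*}
The summands have disjoint supports, $G_{k+3}=G_k$, and $G_k$ is $C_K$-Lipschitz. In block $k$, the factor in front of $D^2\Psi_{k+1}$ is $\sigma^2/K$, while $|(\sigma D_k)^{-1}|=K/\sigma$. So $G_k^{[k]}$ is bounded by $C_*\sigma$ and is $C_*\sigma$-Lipschitz.

Say that a matrix has \emph{type $k$} if it equals $h_k(Y+G_k(\zeta))$ for some $\zeta\in\R^N$ and some traceless $Y$ with $Y^{[k]}=\beta J+\alpha\ell_k(\zeta)$. Multiplication by $\Theta^t$ turns type $k$ into type $k+3t$.

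\medskip
\noindent\textit{Claim 1: The asserted inequality holds for any two matrices of the same type.}

Let $M,M'$ have type $k$, with data $(Y,\zeta)$ and $(Y',\zeta')$. Looking at block $k$, and then using \eqref{E:traceless}, we get the two bounds
\begin{align*}
\lmax(M-M')&\ge h_k(c_0-C_*\sigma)|\zeta-\zeta'|,\\
\lmax(M-M')&\ge h_k\big(|Y-Y'|/N-C_K|\zeta-\zeta'|\big).
\end{align*}
For small $\sigma$, they give $h_k(|Y-Y'|+|\zeta-\zeta'|)\le C_K\lmax(M-M')$. This proves the claim.

\medskip
\noindent\textit{Claim 2: Let $k\ge-1$, and let $x\in aQ$ lie in no box of generation $k+2$. Then $|H(x)|\le C_Kh_k$. Moreover:}
\begin{itemize}
\item[(1)] \textit{If $x$ is in a core of generation $k$, then $H(x)$ has type $k$.}
\item[(2)] \textit{If $x$ is in a box of generation $k+1$, then $|h_k^{-1}H(x)^{[k]}-J|\le C_*\sigma$.}
\item[(3)] \textit{If $x$ is in no core of generation $k$, then, for both signs,}
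\[\lmax\big(\pm(h_k^{-1}H(x)^{[k]}-J)\big)\ge c_0-C_*\sigma.\]
\end{itemize}

Only the $U_j$ with $j\le k+1$ contribute to $H(x)$, and $\sum_{j\le k+1}A_j|S_j^{-1}|^2\le C_Kh_k$. If $x$ is in the core of $v\in\mathcal V_k$, then
\begin{align*}
H(x)=D^2T_v(x)+D^2U_{k+1}(x)=D^2T_v(x)+h_kG_k(\zeta_v(x)).
\end{align*}
This is also true for $k=-1$, because then only $\nu=0$ contributes to $G_k(\zeta_v(x))$. Now \eqref{E:block} gives (1). In case (2), we also have $\zeta_v(x)\in3\sigma Q$, which gives the bound. In case (3), $x$ is in no box of a generation after $k$. So Lemma~\ref{L:Profile}~(iii), applied to $U_k$, and \eqref{E:past} give the bound. This proves the claim.

\medskip
Now let $M=\Theta^tH(x)$ and $M'=\Theta^{t'}H(x')$. Define $k$ and $k'$ so that the last generations of boxes containing $x$ and $x'$ are $k-3t+1$ and $k'-3t'+1$. We prove the inequality for both $M-M'$ and $M'-M$, so we may assume $k\ge k'$. By (1) and (2), $M$ has type $k$ and $|h_k^{-1}M^{[k]}-J|\le C_*\sigma$.

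Claim~2 also applies to $x'$ with the index $k-3t'$. If $x'$ is in a core of that generation, then $M'$ has type $k$, and Claim~1 applies. If not, (3) gives
\begin{align*}
\lmax(\pm(M-M'))\ge(c_0-C_*\sigma)h_k,\qquad\text{while}\qquad|M-M'|\le C_Kh_k.
\end{align*}
We fix $\sigma$ so small that $C_*\sigma\le c_0/2$ here and in Claim~1. The pairs containing the zero matrix are obtained by letting $t$ or $t'$ tend to $-\infty$.

(ii) Let $x\in\Sigma$, $t\ge1$, and $s:=ar^t/2$. Let $e$ be the direction of the coordinate $\eta_1$ in block $0$. By \eqref{E:nested}, the points $x$ and $x\pm se$ lie in the core of some $v\in\mathcal V_{3t}$. By \eqref{E:block},
\begin{align}\label{E:entry}
\partial_e^2(T_v-T)=\beta(\Theta^t-1)\ge\Theta^t/2.
\end{align}
Also $\sum_{j>3t}|U_j|\le C_*A_{3t+1}\le C_*\Theta^ts^2/K$. For large $K$, \eqref{E:core} therefore yields
\begin{align*}
s^{-2}\big[U(x+se)+U(x-se)-2U(x)\big]\ge\Theta^t/4\to\infty\qquad\text{as }t\to\infty.
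\end{align*}
In the direction of $\eta_3$, these quotients tend to $-\infty$. This excludes touching from either side.
\end{proof}

From now on $\sigma$ is fixed. Over three generations the Hessian grows by the factor $\Theta$, which is large with $K$. The next lemma shows that concavity can be passed down three generations at a cost that does not depend on $K$.

For $t\ge0$ and $v\in\mathcal V_{3t}$, take the union of the cores of the descendants of $v$ in $\mathcal V_{3t+3}$. Let $E_v\subset aQ$ be its image under $x\mapsto r^{-t}(x-v)$.

\begin{lemma}\label{L:Corrector}
There is a constant $B_0\ge1$, independent of $K$, $t$, and $v$, and there are functions $\phi_v\in C^\infty(Q)$ with $|\phi_v|+|D\phi_v|+|D^2\phi_v|\le B_0$ and
\begin{align*}
\phi_v\le-1\text{ on }\partial Q,\qquad\phi_v\ge1\text{ on }aQ,\qquad\lmax(D^2\phi_v)\ge1\text{ on }Q\setminus E_v.
\end{align*}
\end{lemma}

\begin{proof}
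The $l$-th coordinate of a child depends only on $\nu_l$ and on the $l$-th coordinates of its ancestors, and the sets $\mathcal N_k$ are products. Each coordinate is subdivided in two out of three consecutive generations. Hence $E_v=\prod_lE_l$, where $E_l\subset[-a,a]$ consists of $K^2$ disjoint intervals of length $2ar$. Their total length is $2a\sigma^3$.

Choose smooth functions $m_l$ supported in $E_l$ with $\int m_l=8N$ and $0\le m_l\le8N/(a\sigma^3)$. For $|\tau|\le1$, put
\begin{align*}
g_l(\tau):=\frac{\tau^2-1}2+\frac12\int\big(1-|\tau-s|-\tau s\big)\,m_l(s)\,ds.
\end{align*}
Then $g_l''=1-m_l$, $g_l(\pm1)=0$, and $g_l\le4N$. On $[-a,a]$, we have $g_l\ge-\frac12+4N(1-3a)\ge4N-\frac52$. So $\phi_v(x):=\sum_lg_l(x_l)-4N(N-1)-1$ has all the stated properties.
\end{proof}

Put $B:=4B_0$. We fix $K$ so large that Lemma~\ref{L:Cascade} holds and
\begin{align}\label{E:K}
\Theta\ge B^2,\qquad 1/r\le\Theta^3,\qquad Br\le1/2.
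\end{align}

\subsection{Proof of Proposition~\ref{P:u0}}
The constants $c$ and $C$ may now depend on $K$ and change from line to line.

Take $R_0\in(0,1/2)$ so small that $|x|^4\le2|\tilde x|^4$ whenever $x,\tilde x\in B_{2R_0}$ and the cubes $x+|x|^4Q$ and $\tilde x+|\tilde x|^4Q$ meet. Choose a maximal family of points $x_i\in B_{R_0}\setminus\{0\}$ for which the cubes $x_i+\frac a3s_iQ$, with $s_i:=|x_i|^4$, are disjoint. By maximality, the cubes $x_i+as_iQ$ cover $B_{R_0}\setminus\{0\}$. The cubes $x_i+s_iQ$ are locally finite away from $0$, and $|x|^4$ is comparable to $s_i$ on the $i$-th of them.

(i) Let $\theta_i$ be the integer power of $\Theta$ with $s_i\le\theta_i<\Theta s_i$. Define
\begin{align*}
u_0(x):=\sum_i\theta_is_i^2\,U\Big(\frac{x-x_i}{s_i}\Big),\qquad\Sigma_0:=\{0\}\cup\bigcup_i(x_i+s_i\Sigma).
\end{align*}
The $i$-th term is supported in $Q_i:=x_i+\frac a4s_iQ$. Part (i) follows from Lemma~\ref{L:Cascade}~(ii).

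(ii) By Lemma~\ref{L:Cascade}~(i), it suffices to write $\Delta=M-M'+O(|x-\tilde x|)$ with $M,M'\in\mathcal K$. On $(x_i+\frac a3s_iQ)\setminus\Sigma_0$, we have
\begin{align*}
D^2u_0(x)=\theta_iH(z)-\theta_iD^2T(z),\qquad z=(x-x_i)/s_i.
\end{align*}
The first term is in $\mathcal K$. The second is $C$-Lipschitz in $x$ and bounded by $Cs_i$. This settles the case in which both points lie in one such cube. In the remaining case, consider either of the two points. If it lies in no $Q_i$, the Hessian there is $0\in\mathcal K$. If it lies in $Q_i$, then $|x-\tilde x|\ge as_i/12$, so the Hessian there is within $C|x-\tilde x|$ of $\mathcal K$.

(iii) Let $\tau_i\ge1$ be the least integer with $(\Theta/B)^{\tau_i}\ge s_i^{-2}$. By \eqref{E:K},
\begin{align}\label{E:tau}
B^{\tau_i}\le Cs_i^{-2},\qquad\Theta^{\tau_i}\le Cs_i^{-4},\qquad r^{-\tau_i}\le Cs_i^{-12}.
\end{align}
A \emph{cell} of \emph{rank} $t$ is a pair $(i,v)$ with $v\in\mathcal V_{3t}$ and $0\le t\le\tau_i$. It is \emph{terminal} if $t=\tau_i$. Its chart is $z(x):=r^{-t}(s_i^{-1}(x-x_i)-v)$, its box is $z^{-1}(Q)$, and its core is $z^{-1}(aQ)$. Boxes of positive rank lie in $Q_i$. In particular, terminal cores are disjoint.

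To a non-terminal cell we attach the term $B^t(s_ir^t)^2\phi_v\circ z$. The \emph{branch} of the cell is the sum of its own term and the terms of its ancestors of rank $0,\dots,t-1$. It is defined on the box of the cell.

Fix a smooth $\chi_1\ge0$, supported in the interior of $aQ$, with $\chi_1(z)=|z|^2/2$ near $\frac a2Q$. Let $W$ be the sum of $B^t(s_ir^t)^2\chi_1\circ z$ over all terminal cells. Put $\psi(0):=0$ and
\begin{align*}
\psi(x):=W(x)+\max\{\text{values at $x$ of the branches defined at $x$}\}.
\end{align*}
Each $x\in B_{R_0}\setminus\{0\}$ lies in a core of rank $0$, so the maximum is at least $c|x|^8$. On the boundary of its box, a branch is either negative (rank $0$) or smaller than the branch of the preceding ancestor. Hence $\psi$ is, locally away from $0$, the maximum of finitely many smooth functions. Let $\psi_x$ be the sum of $W$ and a branch that is maximal at $x$. It touches $\psi$ from below at $x$. Since $Br\le1/2$, we have $\psi(x)\le C|x|^8$ and $|D\psi_x(x)|\le C|x|^4$.

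We next show that $x$ is regular unless $z(x)\in\frac a2Q$ for some terminal cell. Outside the sets $z^{-1}(\frac a4Q)$ of the terminal cells, only generations up to $3\tau_i$ contribute to the $i$-th term of $u_0$, by \eqref{E:nested}. Its second and third derivatives there are at most $C(\Theta/r)^{\tau_i}\le Cs_i^{-16}$. Moreover, the distance from $z^{-1}(\frac a4Q)$ to the complement of $z^{-1}(\frac a2Q)$ is at least $cs_i^{13}$, by \eqref{E:tau}. As $s_i$ is comparable to $|x|^4$ for the cells near $x$, regularity follows.

To verify the alternatives, we use the inequality
\begin{align}\label{E:geom}
B_0\sum_{0\le j<t}B^j\le B^t/3.
\end{align}

\emph{Case 1.} Let $x$ lie in no terminal core. Then $W=0$ near $x$. Let $t$ be the rank of the chosen branch, and put $b:=B^t$. The point $x$ is in the core of no descendant of rank $t+1$. For terminal descendants this is our assumption, and a non-terminal one would have a larger branch. So $z(x)\notin E_v$. By Lemma~\ref{L:Corrector} and \eqref{E:geom}, $\lmax(D^2\psi_x(x))\ge2b/3$. This is (b).

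\emph{Case 2.} Let $x$ lie in the core of a terminal cell $(i,v)$, and put $b:=B^{\tau_i}$. The chosen branch belongs to the index $i$ or has rank $0$. By \eqref{E:geom}, its Hessian has norm at most $b/3$. If $z(x)\in\frac a2Q$, then $D^2W(x)=bI$, and (a) holds. Otherwise $x$ is regular, and \eqref{E:core} and \eqref{E:entry} give
\begin{align*}
|D^2u_0(x)|\ge\theta_i\Theta^{\tau_i}/2\ge b/(2s_i).
\end{align*}
This is (c).

In both cases $|D^2\psi_x(x)|\le Cb$, and $b\le C|x|^{-8}$ by \eqref{E:tau}. \qed

\section{Non-uniqueness}\label{S:Nonunique}
Let $n\ge61$, and write points of $\R^n$ as $X=(x,y)\in\R^N\times\R^{n-N}$, with $N=39$. From now on,
\begin{align*}
\omega(s):=s|\log s|^{400},\qquad\omega(0):=0.
\end{align*}
The following proposition is proved in appendix~\ref{S:Appendix}.

\begin{proposition}\label{P:V}
There are $V\in C^2(\R^n)$ and $s_0,c,C>0$ such that, whenever $h:=|X-\tilde X|\le s_0$,
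\begin{align*}
c\,\omega(h)\le|D_y^2V(\tilde X)-D_y^2V(X)|\le|D^2V(\tilde X)-D^2V(X)|\le C\,\omega(h).
\end{align*}
\end{proposition}

\begin{theorem}\label{T:Nonunique}
For every $n\ge61$, there are an operator $F$ satisfying Assumption~\ref{A:F}, a ball $\Omega=B_R\subset\R^n$, a function $g\in C(\partial\Omega)$, and a function $f$ with
\begin{align*}
|f(X)-f(\tilde X)|\le C\,\omega(|X-\tilde X|)\qquad\text{on }\overline\Omega
\end{align*}
such that \eqref{E:DP} has two different solutions.
\end{theorem}

\begin{proof}
Let $u_0$, $\psi$, and $\Sigma_0$ be as in Proposition~\ref{P:u0}. We take $R<R_0$ with $2R\le\min\{s_0,e^{-1}\}$ and decrease it finitely many times. The constants $c$ and $C$ do not depend on $R$. Fix a non-negative $\chi\in C_c^\infty(\R^N)$ with $|D^2\chi|\le1/4$ whose Hessian on $B_1$ is a positive multiple of the identity. With $\rho:=|X|$, define
\begin{align*}
u(X)&:=u_0(x)+V(X),\\
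\Phi(X)&:=\rho^{-1}+\rho^3\chi(x/\rho^4)+\rho^{-5}\max\{\psi(x)-\rho^{40},0\},\\
w(X)&:=e^{-\Phi(X)},\qquad w(0):=0.
\end{align*}
The function $w$ is continuous, and $0<w\le e^{-1/\rho}$ for $X\ne0$. We will find $F$ and $f$ for which $u$ is a subsolution and $u+w$ is a supersolution. The proof has five parts.

(i) Derivatives of $w$: Fix $X\ne0$. If $\psi(x)\le\rho^{40}$, replace the maximum in $\Phi$ by $0$, and put $b:=1$ and $Y:=0$. Otherwise replace it by the function $\psi_x-|\cdot|^{40}$, take $b$ from Proposition~\ref{P:u0}~(iii), and put $Y:=D^2\psi_x(x)$. In the first case $|x|\le C\rho^5<\rho^4$. In the second case $|x|\ge c\rho^5$. In both, $1\le b\le C\rho^{-40}$.

Call the resulting smooth function $\Phi_X$. Then $w_X:=e^{-\Phi_X}$ touches $w$ from above at $X$. We have $|x|\le C\rho^4$ on the support of the term containing $\chi$. Together with the bounds on $\psi_x$, this gives at $X$
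\begin{align*}
D\Phi_X=D(\rho^{-1})+O(\rho^{-1}),\qquad D^2\Phi_X=\rho^{-5}\big(D^2\chi(x/\rho^4)+Y\big)\oplus0+O(\rho^{-3}).
\end{align*}
Here $\oplus$ refers to the splitting $(x,y)$. Put
\begin{align*}
\mu:=\rho^{-5}w(X),\qquad m:=b\mu,\qquad E:=-D_x^2w_X(X).
\end{align*}
Since $-D^2w_X=w_X(D^2\Phi_X-D\Phi_X\otimes D\Phi_X)$, we obtain at $X$
\begin{align}\label{E:w}
|Dw_X|\ge\tfrac12\rho^3\mu,\qquad|D^2w_X|\le Cm,\qquad|D_y^2w_X|\le C\rho m,\qquad m\le e^{-1/(2\rho)},
\end{align}
and $E=\mu\big(D^2\chi(x/\rho^4)+Y+O(\rho)\big)$. Thus one of the following holds:
\begin{itemize}
\item[(A)] $E\ge cmI$;
\item[(B)] $x$ is regular, $|x|\ge c\rho^5$, and $\lmax(E)\ge m/8$;
\item[(C)] $x$ is regular, $|x|\ge c\rho^5$, and $|D^2u_0(x)|\ge cb\rho^{-4}$.
\end{itemize}

(ii) A dichotomy: Let $\mathcal R:=\{X\in B_R:x\notin\Sigma_0\}$. On this open set, $u$ is $C^2$. For $X,\tilde X\in\mathcal R$, put
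\begin{align*}
p_X&:=D(u+w_X)(X),& M_X&:=D^2(u+w_X)(X),\\
h&:=|X-\tilde X|,&\Delta&:=D^2u_0(\tilde x)-D^2u_0(x),
\end{align*}
and
\begin{align*}
\Gamma:=\tfrac12\min\{1,|p_X-Du(\tilde X)|\}\,|M_X|.
\end{align*}
The quantities $\rho$, $b$, $\mu$, $m$, and $E$ refer to $X$. We claim that either
\begin{align}\label{E:alt1}
\lmax(\Delta+E)\ge c(|\Delta|+m)-C\omega(h)
\end{align}
or
\begin{align}\label{E:alt2}
|\Delta|\le m\quad\text{and}\quad\Gamma\ge cm/\rho.
\end{align}

Since $h\le\omega(h)$, Proposition~\ref{P:u0}~(ii) gives $\lmax(\Delta)\ge c|\Delta|-C\omega(h)$. This implies \eqref{E:alt1} in case (A). It also implies \eqref{E:alt1} whenever $\omega(h)\ge m$, because $|E|\le Cm$.

So let (B) or (C) hold, and let $\omega(h)<m$. Then $h\le m\le e^{-1/(2\rho)}$, and hence $h\le(2\rho)^{400}m$. The point $\tilde x$ lies in the ball of radius $c|x|^{64}\ge c\rho^{320}$ about the regular point $x$. Therefore
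\begin{align*}
|\Delta|+|Du(\tilde X)-Du(X)|\le C\rho^{-320}h\le C\rho^{80}m\le C\rho^{40}\mu.
\end{align*}
In case (B), this gives \eqref{E:alt1}. In case (C), it gives $|\Delta|\le m$ and, by \eqref{E:w},
\begin{align*}
\min\{1,|p_X-Du(\tilde X)|\}\ge\tfrac14\rho^3\mu,\qquad|M_X|\ge|D^2u_0(x)|-C\ge cb\rho^{-4}.
\end{align*}
Multiplying these bounds proves \eqref{E:alt2}.

(iii) A two-point inequality: Let $1\le\Lambda_1\le\Lambda_2$ be constants to be chosen. Let $\cM^\pm$ be the Pucci operators with constants $1$ and $3\Lambda_2$, and define
\begin{align*}
f:=2\Lambda_2\tr D_y^2V.
\end{align*}
By Proposition~\ref{P:V}, $f$ has the required modulus of continuity. We show that
\begin{align}\label{E:twopoint}
f(\tilde X)-f(X)\le\cM^+\big(D^2u(\tilde X)-M_X\big)+\Gamma\qquad\text{for all }X,\tilde X\in\mathcal R.
\end{align}
We have
\begin{align*}
D^2u(\tilde X)-M_X=\Delta\oplus0+\big(D^2V(\tilde X)-D^2V(X)\big)-D^2w_X(X).
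\end{align*}
In the definition of $\cM^+$, we use the matrix $(I+\Lambda_1e\otimes e)\oplus\Lambda_2(2I\pm e'\otimes e')$. Here $e$ is a unit eigenvector for $\lmax(\Delta+E)$. The unit vector $e'$ and the sign are chosen so that $\pm(D_y^2V(\tilde X)-D_y^2V(X))e'\cdot e'$ equals the norm of this difference. By Proposition~\ref{P:V} and \eqref{E:w},
\begin{equation}\label{E:test}
\begin{split}
&\cM^+\big(D^2u(\tilde X)-M_X\big)-\big(f(\tilde X)-f(X)\big)\\
&\qquad\ge\Lambda_1\lmax(\Delta+E)-C(|\Delta|+m)+(c\Lambda_2-C\Lambda_1)\,\omega(h)-C\Lambda_2\rho m,
\end{split}
\end{equation}
with $c$ and $C$ independent of $\Lambda_1$ and $\Lambda_2$.

First fix $\Lambda_1$ so large that, under \eqref{E:alt1}, the first two terms on the right add up to at least $m-C\Lambda_1\omega(h)$. Then fix $\Lambda_2$ so large that the third term is non-negative and absorbs this multiple of $\omega(h)$. Then decrease $R$ so that the last term is at least $-m$. Now \eqref{E:alt1} implies \eqref{E:twopoint}. Under \eqref{E:alt2}, the right-hand side of \eqref{E:test} is at least $-C\Lambda_1m$, while $\Gamma\ge cm/R$. So \eqref{E:twopoint} holds in this case too, after we decrease $R$ once more.

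(iv) The operator: Define, by an extension formula of McShane type,
\begin{align*}
F(M,p):=\sup_{\tilde X\in\mathcal R}\Big\{f(\tilde X)+\cM^-\big(M-D^2u(\tilde X)\big)-\tfrac12\min\{1,|p-Du(\tilde X)|\}\,|M|\Big\}.
\end{align*}
Adding a matrix $P\ge0$ to $M$ increases each expression in braces by at least $\frac12\tr P$ and by at most $(3\Lambda_2+\frac12)\tr P$. Each expression also satisfies \eqref{E:Lip} with $L=\frac12$. Inequality \eqref{E:twopoint} and the choice $\tilde X=X$ give, respectively, the two inequalities
\begin{align}\label{E:classical}
F(M_X,p_X)\le f(X)\le F(D^2u(X),Du(X)),\qquad X\in\mathcal R.
\end{align}
So the supremum is finite at one point, and hence everywhere. It satisfies Assumption~\ref{A:F} with $\lambda=L=\frac12$ and $\Lambda=3\Lambda_2+\frac12$.

(v) The viscosity inequalities: At points of $\mathcal R$, \eqref{E:classical} and ellipticity show that $u$ is a subsolution and $u+w$ is a supersolution. For the latter, note that a function touching $u+w$ from below at $X$ also touches $u+w_X$ from below. At points with $x\in\Sigma_0\setminus\{0\}$, the same remark and Proposition~\ref{P:u0}~(i) show that there are no test functions.

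It remains to treat the subspace $\{x=0\}$. At its points, $u$ and $w$ are differentiable. Indeed, $u_0=O(|x|^{12})$, the function $w$ is smooth near $(0,y)$ if $y\ne0$, and $w\le e^{-1/\rho}$. Let $\varphi\in C^2$, and let $u-\varphi$ have a local maximum at a point $X_0$ of this subspace. We may assume that it is strict. For small $\eps>0$, the function $u-\varphi+\eps|x|$ has a local maximum at a point $X_\eps$, and $X_\eps\to X_0$. By differentiability, $X_\eps$ is not on the subspace. So $\varphi-\eps|x|$ is a test function at $X_\eps$. Since $D^2|x|\ge0$, we get
\begin{align*}
F\big(D^2\varphi(X_\eps),D\varphi(X_\eps)+O(\eps)\big)\ge f(X_\eps).
\end{align*}
Letting $\eps\downarrow0$ gives the subsolution inequality at $X_0$. The argument for $u+w$ is symmetric.

Finally, let $g:=u|_{\partial B_R}$ and $\eta:=\min_{\partial B_R}w>0$. Then $u$ is a subsolution of \eqref{E:DP}, and $u+w-\eta$ is a supersolution of \eqref{E:DP}. The two solutions from Proposition~\ref{P:Extremal} satisfy
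\begin{align*}
\underline u(0)\le u(0)-\eta<u(0)\le\overline u(0),
\end{align*}
so they are different.
\end{proof}

\begin{remark}
We have not optimized the numbers $61$ and $400$. Our results do not decide uniqueness for the moduli $s|\log s|^q$ with $2<q<400$, or for H\"older continuous $f$ in low dimensions. We also do not know whether $F$ in Theorem~\ref{T:Nonunique} can be chosen positively homogeneous in $M$.
\end{remark}

\appendix
\section{On the function $V$ in section~\ref{S:Nonunique}}\label{S:Appendix}
As in \cite{Assouad}, we sum over a lacunary sequence of scales and place neighboring scales in independent directions. Using plane waves makes the resulting map a Hessian.

\begin{proof}[Proof of Proposition~\ref{P:V}]
Let $d:=n-39\ge22$, so that $4n\le d(d+1)/2$. Choose $k_1,\dots,k_{4n}\in\Z^n$, with $y$-components $k_i'$, such that any $n$ of the $k_i$ are linearly independent and the matrices $k_i'\otimes k_i'$ are linearly independent. This is possible because each requirement holds off the zero set of a non-zero polynomial. Choose real numbers $\vartheta_i$ such that $\pi,\vartheta_1,\dots,\vartheta_{4n}$ are linearly independent over $\mathbb Q$.

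Split the indices into sets $I_0$ and $I_1$ of size $2n$. For $j\in\Z$, read modulo $2$, put
\begin{align*}
\Xi_j(X):=\big(\sin(k_i\cdot X+\vartheta_i)\big)_{i\in I_j}.
\end{align*}
At most $n$ of the numbers $\cos(k_i\cdot X+\vartheta_i)$ vanish at any point. Otherwise, an integer relation among $n+1$ of the $k_i$ would put a non-trivial integer combination of the $\vartheta_i$ in $\frac\pi2\Z$. So $\Xi_0$ and $\Xi_1$ are immersions. Since they are periodic, there are $c_1>0$ and $a_1\in(0,1]$ with
\begin{align*}
|\Xi_j(X)-\Xi_j(\tilde X)|\ge c_1|X-\tilde X|\qquad\text{if }|X-\tilde X|\le a_1.
\end{align*}

For a large number $A$ and $j\ge1$, put $l_j:=\exp(-A^j)$ and $\kappa_j:=A^{400j}$. Define
\begin{align*}
V(X):=\sum_{j\ge1}\kappa_jl_j^3\sum_{i\in I_j}\sin(k_i\cdot X/l_j+\vartheta_i).
\end{align*}
Then $V\in C^2(\R^n)$ and $D^2V=-\sum_i\varsigma_i\,k_i\otimes k_i$, where
\begin{align*}
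(\varsigma_i(X))_{i\in I_p}=\sum_{j\ge1,\ j\equiv p\ (2)}\kappa_jl_j\,\Xi_j(X/l_j),\qquad p=0,1.
\end{align*}
By the independence of the $k_i'\otimes k_i'$, both norms in the proposition are comparable to $|\varsigma(X)-\varsigma(\tilde X)|$.

Let $s_0:=a_1l_1$ and $a_1l_{j+1}<h\le a_1l_j$. Then $\omega(h)$ is comparable to $\kappa_jh$, with constants depending on $A$. For large $A$, we have $\kappa_{i+1}l_{i+1}\le\kappa_il_i/2$ for all $i$. Using the Lipschitz bound on the scales up to $j$ and the uniform bound on the others, we obtain
\begin{align*}
|\varsigma(X)-\varsigma(\tilde X)|\le C(\kappa_jh+\kappa_{j+1}l_{j+1})\le C(1+A^{400}/a_1)\,\kappa_jh.
\end{align*}
For the lower bound, we keep only the components in $I_j$. They do not contain the scales $j\pm1$, so
\begin{align*}
|\varsigma(X)-\varsigma(\tilde X)|\ge c_1\kappa_jh-CA^{-800}\kappa_jh-C\kappa_{j+2}l_{j+2},
\end{align*}
with $C$ independent of $A$. Finally, $\kappa_{j+2}l_{j+2}\le A^{800}e^{-A}\kappa_jh/a_1$. For large $A$, the right-hand side is therefore at least $c_1\kappa_jh/2$.
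\end{proof}

\end{document}
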